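\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\sV}{\mathcal V}
\newcommand{\sX}{\mathcal X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[]{Characteristic classes of flat bundles on open varieties lie in Milnor $K$-theory}
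\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the classes in rational algebraic $K$-theory of a local system on a smooth quasi-projective complex variety lie in Milnor $K$-theory, whatever its monodromy at infinity. When the residues are nilpotent, the same holds for the extension of these classes to a compactification.
\end{abstract}
\maketitle

\section{Introduction}

A representation $\rho:\pi\to GL_r(F)$ of a group over a field of characteristic $0$ defines maps
\begin{equation}\label{kappa}
\kappa_i(\rho): H_i(\pi,\Q)\to H_i(GL(F),\Q)\to K_i(F)_\Q,\qquad i\ge 1,
\end{equation}
where the second arrow is the quotient by the decomposable elements. They determine all stable rational characteristic classes of the associated flat bundle. For $F=\C$, the regulator of $\kappa_{2n-1}(\rho)$ gives, modulo torsion, the class $\hat c_n$ of Chern, Cheeger and Simons \cite{CS}. Bloch conjectured \cite{Bl}, and Reznikov proved \cite{R}, that $\hat c_n$ is torsion for $n\ge2$ on a smooth projective variety. Reznikov also treated open varieties $U=X\setminus D$. If $D$ has strict normal crossings and the residues are nilpotent, the classes extend to $X$, by constructions of Deligne, Esnault \cite{E}, and Iyer and Simpson. The latter recently proved that the extended classes are torsion \cite{IS}.

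These theorems concern a small part of \eqref{kappa}. One has $K_i(F)_\Q=\bigoplus_{n\le i}K_i(F)^{(n)}$ under the Adams operations, and the top piece $K_i(F)^{(i)}$ is Milnor's group $K_i^M(F)_\Q$ \cite{So}. The class $\hat c_n$ only sees $K_{2n-1}(\C)^{(n)}$. It is constant in families, so its study reduces to $F=\bar\Q$, where Borel's theorem applies. No such reduction is available for $\kappa_i(\rho)$ itself. In $K_3(\C)^{(2)}$ it would require the rigidity conjecture, and in $K_4(\C)^{(3)}$ the classes of a general group do move.

We show that on algebraic varieties every piece but the top one vanishes.

\begin{thm}\label{main}
Let $X$ be a smooth connected complex projective variety, $D\subset X$ a strict normal crossings divisor, and $U=X\setminus D$. Let $F$ be a field of characteristic $0$ and $\rho:\pi_1(U)\to GL_r(F)$ any representation.
\begin{enumerate}
\item The image of $\kappa_i(\rho):H_i(\pi_1(U),\Q)\to K_i(F)_\Q$ lies in $K_i^M(F)_\Q$ for all $i$.
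\item If the monodromy around $D$ is unipotent, the induced classes on $U$ extend canonically to maps $H_i(X,\Q)\to K_i(F)_\Q$, and these again take values in $K_i^M(F)_\Q$.
\end{enumerate}
\end{thm}

Part (1) applies for instance to all representations of braid groups and, passing to finite index, of mapping class groups. It is sharp: on $(\C^*)^i$, the character $(a_1,\dots,a_i)$ sends the top homology class to a non-zero multiple of $\{a_1,\dots,a_i\}$. One obtains a splitting principle for flat bundles.

\begin{cor}\label{split}
Let $c\in H^*(BGL(F),\Q)$ be a characteristic class which vanishes on the groups of diagonal matrices, that is, on sums of flat line bundles. Then $c$ vanishes on every local system on $U$. In the unipotent case its extension to $X$ vanishes as well.
\end{cor}

The theorem is about the $K$-theory of the coefficient field. It does not settle the questions of Bloch and Esnault \cite{BE} on Chern classes of flat bundles in the Chow and Griffiths groups of $X$.

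The proof constructs relations in $K$-theory from rational curves on the moduli space of $\rho$. We show that each component of this space, once the eigenvalues at infinity are ordered, is birational to a log Calabi--Yau pair of maximal intersection, in such a way that the universal class is ramified only along the boundary. The strata of such a pair are rationally connected. Taking successive residues then reduces the problem to constants in $K_*(\bar\Q)$. These vanish by Borel's theorem and a version in families of Reznikov's argument with harmonic metrics.

That character varieties of curves are log Calabi--Yau is a folklore conjecture, on which there are results of Whang \cite{W}, Arg\"uz--Bousseau \cite{AB} and Su \cite{Su}. In higher dimension we have no presentation of $\pi_1(U)$ to work with. For quasi-unipotent monodromy, we remove the Jordan blocks by Katz's middle convolution and apply the Bedford--Taylor comparison principle to Hitchin's K\"ahler potential. When the eigenvalues move, the moduli space is no longer hyperk\"ahler. We then control its degenerate fibres over the torus of eigenvalues by means of twistor lines and the first variation of a renormalized energy.

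\section{The classes}

From now on all $K$-groups are tensored with $\Q$. We write $k=\bar\Q$ and $\pi=\pi_1(U)$.

Let $S$ be a regular separated noetherian $\Q$-scheme of finite dimension. For $W\subset X$ open in the classical topology, let $\sV(W,S)$ be the exact category of functors from the fundamental groupoid of $W\setminus D$ to vector bundles on $S$, with unipotent monodromy around $D$. The constant functors give a map of spectra $K(S)\to K(\sV(W,S))$.

\begin{claim}
This map is an equivalence if $W$ is a polydisk in which $D$ is a union of coordinate hyperplanes.
\end{claim}
\begin{proof}
Taking logarithms, $\sV(W,S)$ is the category of bundles with commuting nilpotent endomorphisms $N_1,\dots,N_a$. A coherent sheaf with such endomorphisms is a quotient of an object $\mathcal P\otimes\Q[N_1,\dots,N_a]/(N_1,\dots,N_a)^l$ with $\mathcal P$ a bundle. As $S$ is regular, it has a finite resolution in $\sV(W,S)$. Apply the resolution and d\'evissage theorems \cite{Q}.
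\end{proof}

Hence the presheaf $W\mapsto K(\sV(W,S))$ has the same hypercohomology as the constant presheaf $K(S)$, and an object of $\sV(X,S)$ has a class in $\bigoplus_i H^i(X,K_i(S))$. Over $U$ this is the class of the classifying map. This defines the extension in Theorem \ref{main}(2). A construction by Rees modules is given in \cite{IS}; we do not compare the two.

\begin{defn}
Fix $i>n$. In \emph{case} (1), fix an element of $H_i(\pi,\Q)$, and let $\rho:\pi\to GL_r(\sO(S))$ with $S$ affine, possibly singular. In \emph{case} (2), fix an element of $H_i(X,\Q)$, and let $\rho$ have unipotent monodromy around $D$, with $S$ regular. In both cases $\xi(\rho)\in K_i(S)^{(n)}$ is the weight $n$ part of the image of the fixed element.
\end{defn}

We have to show that $\xi(\rho)=0$ over fields. The class $\xi(\rho)$ is functorial in $S$, invariant under conjugation, and additive over fields. Duality is the Adams operation $\psi^{-1}$, so $\xi(\rho^\vee)=(-1)^n\xi(\rho)$.

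Put $p=2n-i$, so that $p<n$. For a complex variety $S$ one has $F^nH^j(S)=0$ for $j\le p$. Beilinson's regulator \cite{Be} thus takes the form
$$\reg:K_i(S)^{(n)}\to H^p_{\mathcal D}(S,\R(n))=H^{p-1}(S(\C),\R(n-1)).$$
For singular $S$ one uses a smooth proper hypercover. The regulator commutes with pull-back, with complex conjugation, and with residues along smooth divisors in smooth varieties \cite{Gi}.

\section{Harmonic metrics}

Let $\sX(\Gamma)$ be the reduced character variety over $k$ of a group $\Gamma$ in rank $r$, and put $\sX=\sX(\pi)$. By the Lefschetz theorem there is a smooth affine curve $C\subset U$ with $\pi_1(C)\to\pi$ surjective. Thus $\sX$ is closed in $\sX(\pi_1C)$. Let $\gamma_1,\dots,\gamma_s$ be loops around the punctures of $C$. In Sections 3 to 6 we fix an embedding $k\subset\C$.

We recall the following from \cite{Si,JZ,M}. A local system $V$ on $U$ or on $C$ is semisimple if and only if it has a tame, purely imaginary, pluriharmonic metric. This metric is unique up to automorphisms of $V$ and is compatible with restriction to $C$. We call it \emph{the} harmonic metric. It decomposes the connection as $\nabla^u+\theta+\theta^*$, and
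$$\nabla_\zeta=\nabla^u+\zeta^{-1}\theta+\zeta\theta^*,\qquad \zeta\in\C^*,$$
is flat. This gives a holomorphic curve $\zeta\mapsto V_\zeta$ in the character variety, with $V_1=V$ and $V_{-1}=\bar V^\vee$. The eigenvalues of $\gamma_j$ move by the rule
\begin{equation}\label{eig}
\lambda\exp(a)\ \longmapsto\ \lambda\exp\bigl(a(\zeta+\zeta^{-1})/2\bigr),\qquad |\lambda|=1,\ a\in\R .
\end{equation}
On local systems for which these eigenvalues all have modulus $1$, the maps $V\mapsto V_\zeta$ with $|\zeta|=1$ form an action of the circle. It preserves irreducibility and the conjugacy classes of the $\gamma_j$.

We need the dependence on $V$, and use a renormalized energy as in \cite{JZ,DM}. View a metric $h$ as an equivariant map to $GL_r(\C)/U(r)$. Normalize distances so that a matrix with eigenvalues $\lambda_\alpha$ has translation length $(\sum\log^2|\lambda_\alpha|)^{1/2}$, and let $\ell_j$ be the translation length of $\gamma_j$. Identify the ends of $C$ with cylinders $\{(x,y)\in\R/\Z\times[0,\infty)\}$, and let $C_R$ be obtained by removing $y>R$. The function
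$$e_R(h)=\int_{C_R}|dh|^2-R\sum_j\ell_j^2$$
is non-decreasing in $R$, because $\int_0^1|\partial_xh|^2dx\ge\ell_j^2$. Put $e(h)=\lim_R e_R(h)$ and $e(V)=\inf_h e(h)$. The length--area inequality on an immersed annulus in $C_0$ gives
\begin{equation}\label{trace}
\log|\tr(\gamma\,|\,V)|\le c_\gamma\bigl(1+\sqrt{e(V)}\bigr),\qquad\gamma\in\pi_1(C).
\end{equation}
In the other direction, a semisimple representation is conjugate to one whose generators and their inverses have norm at most
\begin{equation}\label{KN}
c\,\bigl(1+\max_\gamma|\tr(\gamma\,|\,V)|\bigr),
\end{equation}
with $\gamma$ in a fixed finite set. Indeed, tuples of matrices of norm $1$ which are minimal in their orbit form a compact set disjoint from the null cone.

\begin{claim}\label{cont}
The harmonic metric attains $e(V)$. The function $e$ is locally bounded and lower semicontinuous on $\sX(\pi_1C)(\C)$, and $(V,\zeta)\mapsto V_\zeta$ is continuous. For irreducible $\rho$, the harmonic metric of determinant $1$ at the base point, and the monodromy $\rho_\zeta$ of $\nabla_\zeta$, are continuous in $(\rho,\zeta)$.
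\end{claim}
\begin{proof}
In a suitable unitary frame, write $\rho(\gamma_j)=g_1g_2g_3$ with $g_1$ positive diagonal, $g_2$ upper unipotent and $g_3$ unitary diagonal. On the $j$-th end take the map
$$(x,y)\mapsto g_1^xg_2^x\,{\rm diag}\bigl((1+y)^r,\dots,1+y\bigr)\,U(r),\qquad 0\le x\le 1.$$
Its energy density is $\ell_j^2+O((1+y)^{-2})$, uniformly for bounded $\rho$. By \eqref{KN}, $e$ is locally bounded.

Now let $h_\nu$ be harmonic on $C_{R_\nu}$, with $R_\nu\to\infty$ and $e_{R_\nu}(h_\nu)\le c$, for local systems whose characters tend to that of $V$. The energy on each compact set is bounded, and the target has non-positive curvature. After translation, a subsequence therefore converges smoothly on compact sets to a harmonic $h$, for a local system with the character of $V$. Monotonicity of $e_R$ gives $e(h)\le c$.

Write $\theta=\varphi\,(dx+\sqrt{-1}\,dy)$ on an end. The $L^2$ norm of $\varphi$ on annuli of height $1$ is bounded. Hence so are the holomorphic coefficients of its characteristic polynomial, and $h$ is tame. Since $\int|\partial_yh|^2<\infty$, the endomorphism $\varphi-\varphi^*$ is square integrable, so the limits of the eigenvalues of $\varphi$ are real. Thus $h$ is purely imaginary, and it is the harmonic metric of $V$.

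Applied to the solutions of the Dirichlet problem on $C_R$, with the boundary values of an arbitrary metric on $V$, this shows that the harmonic metric minimizes $e$. Applied to the harmonic metrics of a sequence $V_\nu\to V$, it gives semicontinuity of $e$ and continuity of $V_\zeta$. The last assertion follows because $PGL_r$ acts properly and freely on irreducible representations.
\end{proof}

Let $\iota(\rho)={}^t\bar\rho^{-1}$.

\begin{prop}\label{reg}
Let $\mathcal R\subset\Hom(\pi,GL_r)_\C$ be a locally closed subvariety, stable under conjugation and under $\iota$, on which $\xi$ of the universal representation is defined. Let $\mathcal R'\subset\mathcal R(\C)$ consist of irreducible $\rho$ with $\rho_\zeta\in\mathcal R(\C)$ for all $|\zeta|=1$. Then $\reg(\xi)$ vanishes on $\mathcal R'$.
\end{prop}
\begin{proof}
Duality multiplies $\xi$ by $(-1)^n$, and complex conjugation acts on $\R(n-1)$ by $(-1)^{n-1}$. So $\iota^*\reg(\xi)=-\reg(\xi)$.

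The two pull-backs of $\reg(\xi)$ to $SL_r\times\mathcal R$, by the action and by the projection, agree. As the coefficients are real, they agree on $PGL_r\times\mathcal R$. Conjugating a continuous family in $\mathcal R$ by a continuous map to $PGL_r(\C)$ therefore does not change the pull-back of $\reg(\xi)$.

By Claim \ref{cont}, half a turn of $\zeta$ is a homotopy from the inclusion $\mathcal R'\subset\mathcal R(\C)$ to $\rho\mapsto\rho_{-1}$. This last map is $\iota$ conjugated by the harmonic metric. Hence $\reg(\xi)=-\reg(\xi)$ on $\mathcal R'$.
\end{proof}

\section{The two-form}

Call a rational differential form \emph{symbolic} if, on a finite extension of the function field, it is a $\Q$-linear combination of forms $d\log f_1\wedge\dots\wedge d\log f_q$.

Let $A$ be a field or a discrete valuation ring over $k$, and let $\rho:\pi_1(C)\to GL_r(A)$. Let $A_0\subset A$ be a $k$-subalgebra containing the eigenvalues of the $\rho(\gamma_j)$. Triangulate $C_0$ with one vertex on each boundary circle. Choose frames at the vertices which make the boundary monodromies upper triangular. Evaluating the cocycle
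$$c(g,h)=\tr(g^{-1}dg\wedge dh\,h^{-1})$$
on the resulting $2$-chain of $GL_r(A)$ defines $\omega(\rho)\in\Omega^2_{A/A_0}$.

For a family whose boundary monodromies are constant in these frames, $\omega$ is, up to normalization, Goldman's form $\int_C\tr(a\wedge b)$ on compactly supported classes with values in $\End V$ \cite{Go,GHJW}. Its relation with $K_2$ is well known \cite{FG}.

\begin{claim}\label{omega}
Over a field $A$, the form $\omega(\rho)$ is symbolic and depends only on the semisimplification of $\rho$.
\end{claim}
\begin{proof}
We may assume $A_0$ and $A$ algebraically closed. There are frames in which the boundary monodromies $m_j$ are upper triangular with entries in $A_0$. Change one of them by $g$, with $b=g^{-1}m_jg$ upper triangular. This changes $\omega$ by $\pm c(g,b)$, and
$$c(g,b)=\tr\bigl(\alpha\wedge({\rm Ad}\,b-1)\alpha\bigr),\qquad\alpha=g^{-1}dg .$$
On the variety of such $g$, the matrix $({\rm Ad}\,b-1)\alpha=db\,b^{-1}$ is strictly upper triangular. So this $2$-form is basic for the Borel subgroup, and descends to the projective variety of $m_j$-stable flags. The components of that variety are rational, so the form vanishes on a resolution. Thus $\omega$ is independent of the frames. Frames adapted to a subrepresentation show that it is additive.

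Since $\prod\det m_j=1$, the boundary of our $2$-chain bounds a chain of $GL(A_0)$, on which $c$ vanishes. So $\omega$ is the value of $c$ on a class in $H_2(GL(A),\Z)=K_2(A)_\Z\oplus\Lambda^2A^*$. By Matsumoto's theorem this group is generated by pairs of diagonal matrices, on which $c$ is symbolic.
\end{proof}

\begin{claim}\label{corner}
Let $Y$ be smooth projective of dimension $d$, and let $\Omega\ne0$ be a symbolic $d$-form, regular outside a strict normal crossings divisor $B$. Then $\Omega$ has logarithmic poles, and its residue at some $d$-fold point of $B$ is a non-zero rational number.
\end{claim}
\begin{proof}
If a divisor $E'$ on a finite extension lies over $E$ with ramification index $\mu$, then
\begin{equation}\label{ord}
\ord_{E'}\Omega+1=\mu\,(\ord_E\Omega+1).
\end{equation}
So the poles are simple. Iterated residues of symbolic forms are rational. On a small open set $Y_0$, the class of $\Omega$ lies in $F^d\cap H^d(Y_0,\Q(d))$, and it is non-zero because $\Omega$ is logarithmic \cite{De}. It is therefore not in $W_{2d-1}H^d(Y_0)$. A fortiori its class on $Y\setminus B$ is not in $W_{2d-1}$, which means that some $d$-fold residue is non-zero.
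\end{proof}

The next statement rests on Hitchin's observation \cite{H} that the energy is the Hamiltonian of $\zeta\mapsto V_\zeta$.

\begin{prop}\label{nondeg}
Let $Z$ be an irreducible affine complex variety, finite over a closed subset of $\sX(\pi_1C)$, on which the eigenvalues of the $\gamma_j$ are constant. Assume that at a general point of $Z$, the derivative of $\zeta\mapsto V_\zeta$ at $\zeta=1$ is the image of a tangent vector of $Z$. Then $\omega$ is generically non-degenerate on $Z$.
\end{prop}
\begin{proof}
Choose a smooth dense open set $Z_0$ on which the assumption holds, the conjugacy classes of the $\gamma_j$ are constant, and locally $V=\bigoplus V_\alpha^{m_\alpha}$ with distinct irreducible families $V_\alpha$. The derivative of the character is injective on $\bigoplus H^1(C,\End V_\alpha)$. So the class of $\theta-\theta^*$ in $H^1(C,\End V)$ is that of a tangent vector $v$ of $Z_0$.

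Along a smooth path in $Z_0$, write the connections as $\nabla+b_\epsilon$, with $b_0=0$ and $b_\epsilon$ supported in a fixed compact set. Testing with the harmonic metric of $\nabla$ gives
$$e(\nabla+b_\epsilon)\le e(\nabla)+c\,\epsilon\,{\rm Im}\int_C\tr\bigl(\dot b\wedge(\theta-\theta^*)\bigr)+O(\epsilon^2).$$
The integral is a constant multiple of $\omega(\dot b,v)$. This inequality and Claim \ref{cont} show that $e$ is continuous along the path. If the path is tangent to $\ker\omega$, the upper derivative of $e$ is $\le0$ at every point and in both directions, so $e$ is constant on it.

Suppose $\omega$ is everywhere degenerate. Clearing denominators, we find a non-zero algebraic vector field on $Z$, in $\ker\omega$ and vanishing outside $Z_0$. By \eqref{trace} its complex trajectories are bounded. They are then defined for all complex times, and constant by Liouville's theorem. This is a contradiction.
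\end{proof}

\section{Quasi-unipotent monodromy}

\begin{defn}
Let $S$ be a smooth connected quasi-projective variety, with a strict normal crossings compactification $(Y,B)$. We say that $S$ satisfies (CY) if
\begin{enumerate}
\item[(a)] it carries a non-zero regular symbolic form $\Omega$ of top degree;
\item[(b)] for every divisor $A$ on $Y$, $h^0(m(K_Y+B)+A)$ is bounded for $m\ge1$.
\end{enumerate}
\end{defn}

Condition (b) is independent of $(Y,B)$, and it holds for $S$ if it holds for a dense open subset. Both facts follow from the logarithmic ramification formula. Given (a), we write $G=\dv\Omega+B$, an effective divisor in $|K_Y+B|$.

Let $\sS\subset\sX$ be the locally closed set of irreducible representations for which the $\gamma_j$ lie in given quasi-unipotent conjugacy classes. The aim of this section is

\begin{prop}\label{qu}
Every irreducible component $M$ of $\sS$ has a smooth dense open subset $M^\circ$ which satisfies {\rm (CY)}, and which is stable under the circle for every embedding $k\subset\C$.
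\end{prop}

\begin{claim}\label{Psi}
There are a cocompact Fuchsian group $\Delta$, a character variety $\sM$ of $\Delta$, and a morphism $\Psi:\sS\to\sM$ over $k$ which is finite and bijective onto a locally closed set of irreducible representations. It commutes with the circle for every embedding $k\subset\C$.
\end{claim}
\begin{proof}
Choose a finite map $\phi:\bar C\to\P^1$ whose fibres over $0$ and $\infty$ are unramified and contained in $C$. Let $\Lambda\subset\P^1$ be a finite set containing $0,1,\infty$, the branch points and the images of the punctures. Let $\eta$ be a rank one local system of finite order on $\bar C\setminus\phi^{-1}(0)$, with pairwise distinct local monodromies. Put $W=\phi_*(V|_C\otimes\eta)$ on $\P^1\setminus\Lambda$.

The monodromy of $W$ at $0$ separates the sheets of $\phi$. Hence $V|_C\mapsto W$ is fully faithful and preserves irreducibility. It is a finite map of character varieties, since the eigenvalues of a representation are among those of the induced one. The local monodromies of $W$ lie in fixed quasi-unipotent classes, and the one at $\infty$ is semisimple.

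For a root of unity $\chi\ne1$, the middle convolution $MC_\chi$ is an isomorphism between varieties of irreducible local systems with fixed local classes, if the source has rank $\ge2$. Its effect on Jordan blocks is as follows \cite{Ka,DR}. At a finite point, blocks of eigenvalue $1$ shrink by one, blocks of eigenvalue $\chi^{-1}$ grow by one, and the others keep their size. At $\infty$ only blocks of eigenvalue $1$ grow. All new blocks have size one.

Suppose $W$ has a block of size $\ge2$ at a finite point. Twist by a rank one system of finite order so that this block has eigenvalue $1$, and $1$ is not an eigenvalue at $\infty$. Choose $\chi$ so that $\chi^{-1}$ is not an eigenvalue at any finite point. Then $MC_\chi$ lowers the sum of $({\rm size}-1)$ over all blocks, and the monodromy at $\infty$ stays semisimple. After finitely many steps all local monodromies have order dividing some $l\ge4$. Let $\Delta$ be the fundamental group of $\P^1$ with orbifold points of order $l$ at $\Lambda$. This defines $\Psi$.

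Restriction, finite order twists and finite direct images commute with the circle. The functor $MC_\chi$ is the fibrewise middle cohomology of $W$ tensored with a unitary Kummer system. It is taken along a semistable family of curves, obtained by blowing up $\P^1\times\P^1$ at the diagonal points over $\Lambda$. By the theory of Sabbah and Mochizuki, in the form of the main theorem of \cite{DPS}, such a direct image is computed on the Higgs side by the $L^2$ Dolbeault complex, provided the eigenvalues have modulus $1$. That construction commutes with scaling $\theta$.
\end{proof}

We recall Hitchin's theory \cite[\S\S6, 9]{H}; see \cite{Kon} for parabolic, in particular orbifold, curves. The irreducible locus $\sM^{\rm irr}(\C)$ is a hyperk\"ahler manifold. Its given complex structure is $J$, and the corresponding holomorphic symplectic form is a multiple of $\omega$. The circle acts smoothly, a quarter turn takes $J$ to $\pm K$, and a positive multiple of $e$ is a K\"ahler potential for $J$. In particular, the tangent spaces of a circle-invariant complex submanifold are quaternionic.

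Let $Z^\circ$ be the smooth locus of $\Psi(M)$, let $Z$ be its closure in $\sM$, and let $M^\circ=M\cap\Psi^{-1}(Z^\circ)$. By Zariski's main theorem $M^\circ\cong Z^\circ$.

\begin{claim}\label{codim}
The variety $Z^\circ$ is stable under the circle, and $Z\setminus Z^\circ$ has codimension $\ge2$.
\end{claim}
\begin{proof}
The smooth points of a complex analytic set are those near which it is a $\mathcal C^\infty$ submanifold. So the circle preserves the smooth locus of $\Psi(\sS)$ and each of its components. It therefore preserves $\Psi(M)$ and $Z^\circ$, and by Claim \ref{cont} also $Z$.

It remains to see that all components of a closed invariant algebraic subset of $\sM$ have even dimension. A general point of a component is in the image of a quasi-finite equivariant map $\prod\sM_\alpha^{\rm irr}\to\sM$, $(V_\alpha)\mapsto\bigoplus V_\alpha^{m_\alpha}$. The preimage of the subset is invariant, so its tangent spaces at smooth points are quaternionic.
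\end{proof}

\begin{proof}[Proof of Proposition \ref{qu}]
Let $d=\dim Z$, which we may assume positive. The form $\Omega=\omega^{d/2}$ is symbolic and nowhere zero on the hyperk\"ahler manifold $Z^\circ$, and
\begin{equation}\label{MA}
(dd^ce)^d=c\,|\Omega|^2,\qquad c>0 .
\end{equation}
Choose a finite map $z=(z_1,\dots,z_d):Z\to\mathbb A^d$, and a compactification $(Y,B)$ of $Z^\circ$ on which it extends to $Y\to\P^d$. Let $H$ be the pull-back of the hyperplane at infinity, and put $\tau=\max(1,\log|z_1|,\dots,\log|z_d|)$. There are $c_1,c_2>0$ with
\begin{equation}\label{quad}
c_1\tau^2-c_2\le e\le c_2\tau^2 .
\end{equation}
The left inequality is \eqref{trace}. For the right one, use \eqref{KN} and a piecewise geodesic test map on a closed surface covering the orbifold.

By \eqref{quad}, $e$ extends to a locally bounded plurisubharmonic function on $Y\setminus H$. Its Monge--Amp\`ere measure is locally finite and does not charge $B$ \cite{BT}. By \eqref{MA}, $\Omega$ is then regular on $Y\setminus H$. So every component of $B$ lies in $G$ or in $H$.

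As $H$ is big, it suffices to bound $h^0(mG+aH)$ for fixed $a$. Let $f\neq0$ be a rational function in $H^0(mG+aH)$. It is regular on $Z^\circ$, hence integral over $\C[z]$ by Claim \ref{codim}. Let $p_j\in\C[z]$ be the $j$-th elementary symmetric function of its conjugates, and $\nu=\max_j(\deg p_j)/j$. Then $\log|f|\le\nu\tau+O(1)$, so $f\in H^0(\lceil\nu\rceil H)$. We shall bound $\nu$ independently of $m$ and $f$.

First, the set
$$\Theta=\{\log|f|\ge(a+1)\tau\}$$
has finite $|\Omega|^2$-volume. Indeed, let $s_G$ be a local equation of $G$. Then $|f|\le c|s_G|^{-m}\exp(a\tau)$, so $|s_G|^2\le c'|s_G|\exp(-\tau/m)$ on $\Theta$. The right side vanishes to positive order along every component of $B$, while $|\Omega|^2$ is $|s_G|^2$ times a logarithmic volume form.

Put $\alpha=c_2+2$, $\beta=1+(\alpha+2)/c_1$ and $\epsilon=1/(2\beta)$. Suppose that $\nu\ge2\alpha\beta(a+1)$. For large $R$, consider the plurisubharmonic functions
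$$u=\max(0,\log|f|)/\nu,\qquad v=R\bigl(\alpha u+\epsilon\max(\tau,R)-R\bigr)$$
on $Y\setminus H$. Since $u\le\tau+O(1)$, \eqref{quad} gives $\tau\le\beta R$ on $\{v\ge e\}$. So this set is relatively compact. On it we also have $v\ge0$, whence $\alpha u\ge R/2\ge\tau/(2\beta)$. Therefore $\{v\ge e\}\subset\Theta$.

The measure $\mu_R=(dd^c\max(\tau,R))^d$ is the pull-back of the Haar probability measure on the torus $|z_1|=\dots=|z_d|=\exp R$. Choose $j$ with $\deg p_j=j\nu$. On a subset of this torus of measure $\ge1/2$ we have $\log|p_j|\ge j\nu R-O(1)$. Above each point of that subset there is a point with $u\ge R-O(1)$, and there $v\ge(\alpha-1)R^2-O(R)>e$. Hence $\mu_R\{v>e\}\ge1/2$. The comparison principle \cite{BT} now gives
$$c\int_\Theta|\Omega|^2\ \ge\ \int_{\{v\ge e\}}(dd^ce)^d\ \ge\ \int_{\{v>e\}}(dd^cv)^d\ \ge\ (\epsilon R)^d/2 .$$
This is absurd for large $R$. So $\nu<2\alpha\beta(a+1)$.
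\end{proof}

\section{Moving eigenvalues}

Let $\tilde\sX\subset\sX\times\mathbb G_m^{rs}$ be the finite cover of $\sX$ which orders the eigenvalues of each $\gamma_j$. Let $M$ now be a component of $\sX$ whose general point is irreducible, and let $N$ be the normalization of a component of $\tilde\sX$ dominating $M$. We prove

\begin{prop}\label{total}
The smooth locus $N^{\rm sm}$ satisfies {\rm (CY)}.
\end{prop}

Let $t:N\to T$ be the map to the closure of the image of $N$ in $\mathbb G_m^{rs}$. By Esnault--Kerz \cite{EK}, representations with quasi-unipotent monodromy at infinity are Zariski dense in $\sX$. So torsion points are dense in $T$, and $T$ is a torsion translate of a subtorus \cite{L}. Let $\Omega_T$ be its standard invariant volume form, and $T'$ the normalization of $T$ in $k(N)$. Let $d=\dim N-\dim T$.

Let $N^\circ\subset N$ be the preimage of the smooth locus of $\tilde\sX$. For $x\in N^\circ$, the curve $V(x)_\zeta$ with the eigenvalues \eqref{eig} lifts to a holomorphic curve $f_x:\C^*\to N$ with $f_x(1)=x$.

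\begin{claim}\label{reduced}
Every prime divisor $w'\subset T'$ is dominated by a prime divisor $E\subset N$ along which $t$ is generically smooth.
\end{claim}
\begin{proof}
Let $w\subset T$ be the image of $w'$. We first find a general point $t_0\in w$, and a real vector $b$ in the Lie algebra of $T$, transversal to $w$ at $t_0$, such that
$$\text{either}\quad b=\log|t_0|\quad\text{or}\quad\log|t_0|=0.$$
If the first choice is impossible, then $\log|t|$ is tangent to $w$ at all its smooth points. Apply $\bar\partial$ to the pairing of $\log|t|$ with a local holomorphic conormal. This shows that the tangent spaces of $w$, as subspaces of the Lie algebra, are stable under complex conjugation. As they vary holomorphically, they are constant. So $w$ is a translate of a subtorus, and since $\log|t|$ is tangent to it, its points of modulus $1$ are Zariski dense. The second choice is then possible.

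Let $t_0'\in w'$ lie over $t_0$. For small $\epsilon>0$ there are points $x\in N^\circ$ over $t_0\exp(\epsilon b)$ whose image in $T'$ is close to $t_0'$. By \eqref{eig}, as $\zeta$ moves on the unit circle from $1$, the point $t(f_x(\zeta))$ runs along the segment $t_0\exp([0,\epsilon]b)$. It reaches $t_0$ at a point $\zeta_\epsilon$ of real part $1/(1+\epsilon)$ in the first case, and at $\zeta_\epsilon=\sqrt{-1}$ in the second. As $T'\to T$ is finite, $f_x(\zeta_\epsilon)$ lies over $t_0'$. As $\zeta_\epsilon\neq\pm1$, the curve $t\circ f_x$ meets $w$ transversally there. In particular the fibre $N_{t_0'}$ is not empty. Since $t_0'$ is general, it has pure dimension $d$ and meets only those components of $t^{-1}(w)$ which dominate $w'$.

Let $Q\subset t^{-1}(w)$ consist of the points which are singular on $N$ or on $t^{-1}(w)_{\rm red}$, or which lie in the closure of $N\setminus(N^\circ\cup t^{-1}(w))$. It has codimension $\ge2$ in $N$, so $\dim Q_{t_0'}<d$. Let $\zeta_0=\lim_{\epsilon\to0}\zeta_\epsilon$. On the image of $N_{t_0'}$ in $\sX$, the map $V\mapsto V_{\zeta_0}$ is either the identity or part of the circle action. It is thus continuous and injective. For reasons of dimension there is $x_0\in N_{t_0'}\setminus Q$ such that $V(x_0)_{\zeta_0}$ is not in the image of $Q_{t_0'}$.

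The map $t$ is open at $x_0$, so the points $x$ above can be chosen to tend to $x_0$. By Claim \ref{cont}, $f_x(\zeta_\epsilon)\notin Q$ for small $\epsilon$. At this point an equation of $w$ vanishes to order one along $f_x$. Hence the component $E$ of $t^{-1}(w)$ through it has multiplicity one.
\end{proof}

\begin{claim}\label{nozero}
The integer $d$ is even, and $\Omega=\omega^{d/2}\wedge t^*\Omega_T$ is a non-zero regular symbolic form on $N^{\rm sm}$. It does not vanish along the divisors $E$ of Claim \ref{reduced}.
\end{claim}
\begin{proof}
Let $x$ be a point at which $t$ is smooth, and let $x_\nu\in N^\circ$ tend to $x$. By Claim \ref{cont}, the finiteness of $N\to\sX$ and Montel's theorem, a subsequence of the $f_{x_\nu}$ converges near $\zeta=1$ to a holomorphic lift of $V(x)_\zeta$ through $x$. By \eqref{eig}, its derivative at $\zeta=1$ is tangent to the fibre of $t$. Proposition \ref{nondeg} thus shows that $\omega$ is generically non-degenerate on the general fibres of $N\to T$ and of $E\to w$. Both have dimension $d$. So $d$ is even and $\Omega\ne0$. By Claim \ref{omega}, $\Omega$ is symbolic and defined over $k(N)$.

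For any prime divisor of $N$, the traces are integral along it. So the generic representation has a stable lattice over a discrete valuation ring $\sO'$ above it, in a finite extension of $k(N)$. Choosing the frames over $\sO'$ lifts $\omega$ to $\tilde\omega\in\Omega^2_{\sO'/k}$. Hence $\Omega$ is regular, by \eqref{ord}.

For the divisor $E$, let $y$ be a uniformizer of $\sO'$ and $\mu$ the ramification index. To leading order, $t^*\Omega_T$ is a unit times $y^{\mu-1}dy\wedge\Omega_w$, with $\Omega_w$ a volume form of $w$. By Claim \ref{omega}, the restriction of $\tilde\omega$ to the fibres of $\{y=0\}\to w$ is the form of the semisimplified family, which is non-degenerate. So $\Omega$ has order $\mu-1$ on $\sO'$, and $\ord_E\Omega=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{total}]
Let $\bar T'$ be the normalization in $T'$ of a projective toric compactification of $T$. Let $(Y,B)$ compactify $N^{\rm sm}$, with a morphism $q:Y\to\bar T'$. Its generic fibre is geometrically integral. Fix a divisor $A$ on $Y$.

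Take a general point of $T'$ lying over a torsion point of $T$. The fibre of $N$ there is the normalization of the closure of a component of some $\sS$. By Proposition \ref{qu}, the fibre of $N^{\rm sm}$ satisfies condition (b). By semicontinuity so does the generic fibre. As $G$ is effective, the generic stalks of the sheaves $q_*\sO(mG+A)$ increase with $m$. They are therefore equal, for $m\ge m_0$, to a fixed finite-dimensional $k(T')$-subspace $L\subset k(Y)$.

Next, every prime divisor $w'\subset\bar T'$ is dominated by a prime divisor $E_{w'}\not\subset G$ of $Y$. If $w'$ meets $T'$, this is Claim \ref{nozero}. Otherwise, apply Claim \ref{corner} to $\omega^{d/2}$ on the geometric generic fibre. It gives a stratum $P$ of $B$, generically finite over $\bar T'$, on which the residue of $\Omega$ is a non-zero constant multiple of $\Omega_T$. This residue has a pole along a divisor $P'\subset P$ dominating $w'$. So $P'\not\subset G$, and we take a component of $q^{-1}(w')$ containing $P'$.

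The valuation $\ord_{E_{w'}}$ defines a norm on $L$. It remains a norm after completing $k(T')$ at $w'$, since the generic fibre is geometrically integral. It is thus equivalent to the norm given by any lattice. Every $f\in H^0(mG+A)$ satisfies $\ord_{E_{w'}}f\ge-\ord_{E_{w'}}A$, a bound independent of $m$.

Let $w'_1,\dots,w'_l$ be the divisors of $\bar T'$ dominated by components of $G$. We have shown that there is $c$ such that all the spaces $H^0(mG+A)$ consist of rational sections of $q_*\sO(m_0G+A)$ with poles of order $\le c$ along the $w_j'$, and with no other poles in codimension one. Such sections form a finite-dimensional space.
\end{proof}

\section{Residues}

We use Rost's complexes \cite{Ro} for the cycle module $K_*$. A class in $K_*$ of the function field of a normal variety $Y$ is \emph{unramified on $Y$} if its residues along all prime divisors of $Y$ vanish. On a smooth projective rationally connected variety over an algebraically closed field, unramified classes are constant, by decomposition of the diagonal. Recall also that rational $K$-groups inject under field extensions.

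Our models are singular, so we need a purity statement. An induction of this kind along the minimal model program is used for Kato homology in \cite{T}.

\begin{lem}\label{purity}
Let $(Y,B)$ be a projective dlt pair over $k$. A class which is unramified on $Y$ is unramified on a resolution of $Y$.
\end{lem}
\begin{proof}
We argue by induction on $\dim Y$. Perturbing $B$, we may assume the pair klt. On a log resolution, take as boundary the strict transform of $B$ plus all exceptional divisors with coefficient $1$. The minimal model program over $Y$ with ample scaling terminates and contracts all these divisors \cite[Theorem 1.8]{Bi}. Flips do not affect residues. So it suffices to treat a single divisorial contraction $\phi$, with exceptional divisor $E$, and a class whose only possible residue is $\eta$, along $E$.

By adjunction $E$ is normal and underlies a dlt pair. As Rost's differential has square zero, $\eta$ is unramified on $E$, hence on a resolution of $E$ by induction. Let $\Phi$ be a component of the geometric generic fibre of $E\to\phi(E)$. It is log Fano of positive dimension, so its resolution is rationally connected \cite{Z}. Therefore $\eta$ becomes a constant $\eta_0$ on $\Phi$.

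Let $mE$ be Cartier. The direct image of $\eta$ in the ambient variety is a boundary. The self-intersection formula then gives $c_1(\sO(mE))\cap\eta=0$ in the homology of Rost's complex of $E$. Restrict to $\Phi$, intersect with $A^{\dim\Phi-1}$ for an ample $A$, and push forward to the point. We get $(mE\cdot A^{\dim\Phi-1}\cdot\Phi)\,\eta_0=0$. Since $-E$ is $\phi$-ample, $\eta_0=0$, so $\eta=0$.
\end{proof}

A \emph{maximal Calabi--Yau pair} is a projective dlt pair $(Y,B)$ with $K_Y+B\sim_\Q0$ which has a zero-dimensional stratum. Such a $Y$ is rationally connected \cite[18, 19]{KX}. Each component of $\lfloor B\rfloor$, with its different, is again a maximal Calabi--Yau pair \cite[4.19, 4.40]{Ko}.

\begin{prop}\label{inj}
Let $S$ satisfy {\rm (CY)} over $k$, and let $\eta\in K_i(k(S))^{(n)}$, with $n<i$, be unramified on $S$. Suppose that for every embedding $k\subset\C$ the class $\reg(\eta)$ vanishes on a dense Zariski open set. Then $\eta=0$.
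\end{prop}
\begin{proof}
By (CY), the log canonical divisor of a compactification of $S$ has numerical dimension zero. By Gongyo's theorem \cite{Gon}, the compactification has a birational contraction to a dlt pair $(Y,B)$ with $K_Y+B\equiv0$. The transform of the effective divisor $G$ is then zero, so $\dv\Omega=-B$. Claim \ref{corner}, applied on a log resolution, shows that $(Y,B)$ has maximal intersection in the sense of \cite{KX}. So it is a maximal Calabi--Yau pair. Prime divisors of $Y$ outside $B$ are divisors of $S$, so $\eta$ has residues only along $B$.

We now prove the vanishing for any maximal Calabi--Yau pair and any such $\eta$ with residues only along $\lfloor B\rfloor$, by induction on the dimension. Let $E$ be a component of $\lfloor B\rfloor$. The residue $\partial_E\eta$ lies in $K_{i-1}(k(E))^{(n-1)}$, and its regulators vanish generically. It has residues only where $E$ meets the other components of $\lfloor B\rfloor$. By induction $\partial_E\eta=0$.

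Thus $\eta$ is unramified on $Y$. By Lemma \ref{purity} and rational connectedness, it is a constant in $K_i(\bar\Q)^{(n)}$. By Borel's theorem this group is zero unless $i=2n-1\ge3$. In that case the regulators for all embeddings are jointly injective \cite{Bo,Bu}. So $\eta=0$.
\end{proof}

\begin{thm}
In both cases {\rm(1)} and {\rm(2)}, $\xi(\rho)=0$ for every representation $\rho$ over a field $F$ of characteristic $0$. Thus Theorem \ref{main} holds.
\end{thm}
\begin{proof}
We may assume that $F$ is algebraically closed and, by additivity, that $\rho$ is irreducible. In case (1), let $M$ be a component of $\sX$ through $\rho$, and put $S=N^{\rm sm}$. In case (2), let $\sS$ be defined by the unipotent conjugacy classes of the $\rho(\gamma_j)$, let $M$ be a component of $\sS$ through $\rho$, and put $S=M^\circ$. By Propositions \ref{total} and \ref{qu}, $S$ satisfies (CY).

The generic representation is defined over a finite Galois extension of $k(S)$, and is isomorphic to its Galois conjugates. So its class descends to $\eta\in K_i(k(S))^{(n)}$. Above every prime divisor of $S$ the representation has a stable lattice, so $\eta$ is unramified on $S$.

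For each embedding $k\subset\C$, the regulator of $\eta$ vanishes generically, by Proposition \ref{reg} and a transfer. In case (1) we apply that proposition with $\mathcal R=\Hom(\pi,GL_r)$ and $\mathcal R'$ the irreducible locus. In case (2) we take for both the preimage of $M^\circ$, which is smooth, and is stable under $\rho\mapsto\rho_\zeta$ for $|\zeta|=1$, hence under $\iota$. Proposition \ref{inj} gives $\eta=0$.

Finally, let $\tilde{\mathcal R}$ be a resolution of the irreducible variety of all irreducible representations over $M$. The class $\xi\in K_i(\tilde{\mathcal R})$ vanishes at the generic point. By Quillen's proof of Gersten's conjecture \cite{Q}, it vanishes in every local ring, and hence at every $F$-point. One of these points lies over $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{split}]
Rationally, $BGL(F)^+$ is the product of the Eilenberg--MacLane spaces $K(K_i(F),i)$. Its homology is the free graded commutative algebra on the primitive elements $K_{>0}(F)$. By the theorem, the homology of $\pi$, respectively of $X$, maps into the subalgebra generated by $K^M_{>0}(F)$. On the other hand, the image of the homology of the diagonal matrices is a Hopf subalgebra, whose image in the indecomposables contains all symbols. By the Milnor--Moore theorem it contains $K^M_{>0}(F)$, hence the subalgebra these generate. So $c$ vanishes on that subalgebra.
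\end{proof}

\begin{thebibliography}{GHJW}
\bibitem[AB]{AB} H. Arg\"uz, P. Bousseau, Log Calabi--Yau compactifications of $SL(2,\C)$ character varieties, arXiv:2608.10918.
\bibitem[BT]{BT} E. Bedford, B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982); Fine topology, \v Silov boundary, and $(dd^c)^n$, J. Funct. Anal. 72 (1987).
\bibitem[Be]{Be} A. Beilinson, Higher regulators and values of $L$-functions, J. Soviet Math. 30 (1985).
\bibitem[Bi]{Bi} C. Birkar, Existence of log canonical flips and a special LMMP, Publ. Math. IH\'ES 115 (2012).
\bibitem[Bl]{Bl} S. Bloch, Applications of the dilogarithm function in algebraic $K$-theory and algebraic geometry, Proc. Int. Symp. Algebraic Geometry, Kyoto 1977.
\bibitem[BE]{BE} S. Bloch, H. Esnault, Algebraic Chern--Simons theory, Amer. J. Math. 119 (1997).
\bibitem[Bo]{Bo} A. Borel, Stable real cohomology of arithmetic groups, Ann. Sci. ENS 7 (1974).
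\bibitem[Bu]{Bu} J. I. Burgos Gil, The regulators of Beilinson and Borel, CRM Monograph Series 15, 2002.
\bibitem[CS]{CS} J. Cheeger, J. Simons, Differential characters and geometric invariants, Lecture Notes in Math. 1167, 1985.
\bibitem[DM]{DM} G. Daskalopoulos, C. Mese, Infinite energy harmonic maps from Riemann surfaces to CAT(0) spaces, J. Geom. Anal. 33 (2023).
\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).
\bibitem[DR]{DR} M. Dettweiler, S. Reiter, An algorithm of Katz and its application to the inverse Galois problem, J. Symbolic Comput. 30 (2000).
\bibitem[DPS]{DPS} R. Donagi, T. Pantev, C. Simpson, Direct images in non abelian Hodge theory, arXiv:1612.06388.
\bibitem[E]{E} H. Esnault, Algebraic differential characters of flat connections with nilpotent residues, arXiv preprint, October 2007.
\bibitem[EK]{EK} H. Esnault, M. Kerz, Local systems with quasi-unipotent monodromy at infinity are dense, Israel J. Math. 257 (2023).
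\bibitem[FG]{FG} V. Fock, A. Goncharov, Moduli spaces of local systems and higher Teichm\"uller theory, Publ. Math. IH\'ES 103 (2006).
\bibitem[Gi]{Gi} H. Gillet, Riemann--Roch theorems for higher algebraic $K$-theory, Adv. Math. 40 (1981).
\bibitem[Go]{Go} W. Goldman, The symplectic nature of fundamental groups of surfaces, Adv. Math. 54 (1984).
\bibitem[Gon]{Gon} Y. Gongyo, On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero, Math. Res. Lett. 18 (2011).
\bibitem[GHJW]{GHJW} K. Guruprasad, J. Huebschmann, L. Jeffrey, A. Weinstein, Group systems, groupoids, and moduli spaces of parabolic bundles, Duke Math. J. 89 (1997).
\bibitem[H]{H} N. Hitchin, The self-duality equations on a Riemann surface, Proc. London Math. Soc. 55 (1987).
\bibitem[IS]{IS} J. Iyer, C. Simpson, Torsion of extended Chern--Simons classes for canonical extensions of flat bundles, arXiv:2608.20877.
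\bibitem[JZ]{JZ} J. Jost, K. Zuo, Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties, J. Differential Geom. 47 (1997).
\bibitem[Ka]{Ka} N. Katz, Rigid local systems, Ann. of Math. Studies 139, 1996.
\bibitem[Ko]{Ko} J. Koll\'ar, Singularities of the minimal model program, Cambridge Tracts in Math. 200, 2013.
\bibitem[KX]{KX} J. Koll\'ar, C. Xu, The dual complex of Calabi--Yau pairs, Invent. Math. 205 (2016).
\bibitem[Kon]{Kon} H. Konno, Construction of the moduli space of stable parabolic Higgs bundles on a Riemann surface, J. Math. Soc. Japan 45 (1993).
\bibitem[L]{L} M. Laurent, \'Equations diophantiennes exponentielles, Invent. Math. 78 (1984).
\bibitem[M]{M} T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II, Mem. Amer. Math. Soc. 185 (2007).
\bibitem[Q]{Q} D. Quillen, Higher algebraic $K$-theory I, Lecture Notes in Math. 341, 1973.
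\bibitem[R]{R} A. Reznikov, All regulators of flat bundles are torsion, Ann. of Math. 141 (1995); Rationality of secondary classes, J. Differential Geom. 43 (1996).
\bibitem[Ro]{Ro} M. Rost, Chow groups with coefficients, Doc. Math. 1 (1996).
\bibitem[Si]{Si} C. Simpson, Harmonic bundles on noncompact curves, J. Amer. Math. Soc. 3 (1990).
\bibitem[So]{So} C. Soul\'e, Op\'erations en $K$-th\'eorie alg\'ebrique, Canad. J. Math. 37 (1985).
\bibitem[Su]{Su} T. Su, Log Calabi--Yau compactifications of relative character varieties, arXiv:2611.39056.
\bibitem[T]{T} Z. Tian, Zero cycles on rationally connected varieties over Laurent fields, arXiv:2010.04996.
\bibitem[W]{W} J. P. Whang, Global geometry on moduli of local systems for surfaces with boundary, Compos. Math. 156 (2020).
\bibitem[Z]{Z} Q. Zhang, Rational connectedness of log $\Q$-Fano varieties, J. reine angew. Math. 590 (2006).
\end{thebibliography}

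\end{document}
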